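\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{Defi}{Definition}
\newtheorem*{Remark}{Remark}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{claim}[subsection]{Claim}
\newtheorem{corr}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\one}{\mathbf 1}
\newcommand{\BC}{\mathscr B}
\newcommand{\sBC}{s\mathscr B}
\newcommand{\X}{\mathscr X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
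\newcommand{\cD}{\mathcal D}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\MZ}{\mathrm M\mathbb Z}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\KR}{KR}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Four}{Four}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\pagestyle{plain}
\title{Microlocal broken symmetries and a finite spectrum for $sl(N)$-link homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kitchloo's spectrum of strict broken symmetries produces spectral sequences that begin with Khovanov--Rozansky homology. That spectrum is infinite, its Borel cohomology sees only the number of components of the link, and the $sl(N)$ theories require twisted coefficients and an algebraic specialization. We replace the Borel construction by a microlocal trace. For every $N\geq 1$ and every link $L$ this gives a finite cellular motivic spectrum $\X_N(L)$ over $\Z$, which is a link invariant. Its weight complex is the integral $sl(N)$ complex, and the mod $p^m$ motivic cohomology of its fiber at $p$ is bigraded $sl(N)$-link homology mod $p^m$. Its complex realization is a finite spectrum. The singular cohomology of that spectrum is the abutment of a spectral sequence starting from integral $sl(N)$-link homology, which collapses at all primes beyond an explicit bound.
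\end{abstract}

\tableofcontents

\section{Introduction}

\noindent
In \cite{Ki1,Ki2}, Kitchloo attaches to a link $L$, given as the closure of an $r$-stranded braid, a filtered $\mathrm U(r)$-spectrum glued from Bott--Samelson spaces along the cube of resolutions. By the main theorem of \cite{Ki2}, Borel cohomology turns the filtration into a spectral sequence whose $E_2$-term is triply graded link homology and whose later pages are link invariants. A second spectral sequence uses cohomology twisted by a power series with formal coefficients. It yields $sl(N)$-link homology once these coefficients are specialized algebraically in the $E_1$-term. This was conjectured in \cite{Ki2} and proved by Mej\'ia-G\'omez \cite{Go}.

\medskip\noindent
These results do not yet provide a homotopy type whose cohomology is link homology. No spectrum is produced for an individual value of $N$. Moreover, link homology occurs only as a page: the Borel cohomology of the limiting spectrum depends on nothing but the number of components of $L$. This article addresses both points. We keep the cube of Bott--Samelson varieties, and change the way in which it is closed up.

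\medskip\noindent
Let $B\subset G=\GL_r$ be the upper triangular subgroup. The cube of a braid $w$ defines a $B$-equivariant sheaf of motivic spectra $\sBC(w)$ on $G/B$. Its microlocalization $\mu\,\sBC(w)$ at the base flag is a sheaf on the cotangent space there, which is the space $\fn$ of strictly upper triangular matrices.

\begin{Defi}(The microlocal trace; see definitions \ref{trace} and \ref{spectrum})

\noindent
Let $Y_r$ be the quotient by $B$ of the space of tuples $(z,v_1,\ldots,v_N)$, where $z\in\fn$ and the vectors $v_i$ generate the standard representation under $z$. It is an iterated $\Pp^{N-1}$-bundle. The spectrum $\X_N(L)$ is the dual of the global sections of $\mu\,\sBC(w)$ over $Y_r$, after a Thom twist that corrects for the framing.
\end{Defi}

\noindent
Write $\KR_N^{t,s}(L)$ for integral $sl(N)$-link homology \cite{KR}, in its foam version \cite{RW,ETW}. Here $t$ is the homological degree and $s$ the quantum degree. We normalize so that $s$ is always even and the unknot has homology $\Z[x]/(x^N)$ with $|x|=2$.

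\begin{ThmA}
For each $N\geq1$, the finite cellular motivic spectrum $\X_N(L)\in\SH(\Z)$ is, up to equivalence, an invariant of the oriented link $L$. Its value on the unknot is $\Sigma^\infty\Pp^{N-1}_+$. The weight complex of its dual motive is homotopy equivalent to the bigraded integral $sl(N)$ complex of $L$. For every prime $p$ and every $m\geq 1$,
\[ \Ho^{a,b}(\X_N(L)_{\F_p};\Z/p^m)\;\cong\;\KR_N^{a-2b,\,2b}(L;\Z/p^m). \]
\end{ThmA}

\begin{ThmB}
The complex realization $X_N(L)$ of $\X_N(L)$ is a finite spectrum and a link invariant. There is a spectral sequence
\[ E_2^{t,s}=\KR_N^{t,s}(L)\;\Rightarrow\;\Ho^{t+s}(X_N(L);\Z) \]
whose pages $E_q$, $q\geq2$, are link invariants. Localized at a prime $p$, the differential $d_q$ vanishes unless $q\equiv1 \bmod 2(p-1)$. Let $h$ be the difference between the largest and smallest $t$ with $\KR^{t,*}_N(L)\neq0$. If $2(p-1)>h$, then
\[ \Ho^n(X_N(L);\Z_{(p)})\;\cong\;\bigoplus_{t+s=n}\KR_N^{t,s}(L;\Z_{(p)}). \]
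In particular, this isomorphism always holds with rational coefficients.
\end{ThmB}

\noindent
For knots, triply graded homology also survives to the rational cohomology of a finite spectrum, by taking $N$ large (corollary \ref{HHH}).

\begin{Remark}
One would like the spectral sequence of Theorem B to collapse at every prime. We do not prove this, and do not know whether it is true. At the primes with $2(p-1)\leq h$, the exact statements are those of Theorem A. We also do not know whether $X_N(L)$ distinguishes links with the same homology.
\end{Remark}

\noindent
Stable homotopy types for $N=2$ are due to Lipshitz--Sarkar \cite{LS} and Hu--Kriz--Kriz \cite{HKK}. For general $N$, Jones--Lobb--Sch\"utz \cite{JLS} treat matched diagrams, and Hu--Kriz--Somberg \cite{HKS} work at a large prime. Our construction needs neither restriction. It does not specialize to that of \cite{LS}, since a class of bidegree $(t,s)$ corresponds here to a cell of dimension $t+s$. Soergel bimodules over ring spectra were studied by Liu \cite{Liu}. Sheaf-theoretic models of triply graded homology, in which weights supply a grading, are due to Webster--Williamson \cite{WW} and Bezrukavnikov--Tolmachov \cite{BT}. The varieties $Y_r$ are the convolution varieties used by Cautis--Kamnitzer \cite{CK}, and cyclic vectors also enter the work of Oblomkov--Rozansky \cite{OR}; those theories are built from coherent sheaves and matrix factorizations. Other borrowed tools are credited where they appear.

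\medskip\noindent
Sections \ref{sheaves} and \ref{Markov} construct the spectrum and prove invariance. Section \ref{Soergel} identifies its weight complex, and section \ref{SS} deduces the two theorems. Two technical claims are proved in the Appendices.

\section{Broken symmetries as motivic sheaves}\label{sheaves}

\noindent
All schemes and stacks are over $\Z$. We use the six operations on the categories $\SH(X)$ of motivic spectra, together with base change, the projection formula, localization, homotopy invariance and purity \cite{Ay,CD}. On quotient stacks we use the Borel-type extension by smooth descent, where these properties hold for representable maps \cite{Ch,KhR}. Equivalences can be checked there after forgetting the group action.

\medskip\noindent
Write $\Gamma(X,-)$ for the pushforward to $\SH(\Z)$. The Thom sphere $S^\xi$ of a virtual bundle depends, up to equivalence, only on the class of $\xi$ in $K_0$. For the trivial line bundle it is $\one(1)[2]$. For a line bundle $\cL$ we have $S^{\cL}\simeq S^{\cL^\vee}$, since inversion identifies the complements of the two zero sections. If $a$ is a torsor under a vector bundle $E$, then
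\begin{equation}\label{affine}
a_*a^*\simeq \mathrm{id},\qquad a_!a^*\simeq S^{-E}\otimes(-).
\end{equation}
If $a$ has a section $o$ with open complement $u$, then the counit $a_!o_*o^!a^*\to a_!a^*$ is an equivalence by homotopy invariance. Hence
\begin{equation}\label{vanish}
a_!u_*\one=0.
\end{equation}

\begin{defn}(The Hecke category)

\noindent
The stack $B\backslash G/B$ classifies a rank $r$ bundle $V$ with two full flags $F,F'$. Let $\cH_r=\SH(B\backslash G/B)$, with the convolution product $*$. Let $T\subset B$ be the diagonal torus, and put $\cL_j=F_j/F_{j-1}$ and $\alpha_i=\cL_i\otimes\cL_{i+1}^\vee$. For $A\in\SH(BT)$, let $\tw A\in\cH_r$ be the pullback of $A$ to the closed substack $BB=\{F=F'\}$. We abbreviate $\tw{S^\xi}$ to $\tw\xi$. The unit is $\delta=\tw{\one}$.

\smallskip\noindent
Let $\BC_i$ be the constant sheaf on the closed substack where $F_j=F'_j$ for all $j\neq i$. Let $u$ be the inclusion of its open part $F_i\neq F'_i$, and put $\Delta_i=u_!\one$ and $\nabla_i=u_*\one$. Localization and purity give cofiber sequences
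\begin{equation}\label{skein}
\Delta_i\to\BC_i\to\delta,\qquad \tw{-\alpha_i}\to\BC_i\to\nabla_i .
\end{equation}
For a positive indexing sequence $I=(i_1,\ldots,i_k)$, put $\BC(I)=\BC_{i_1}*\cdots*\BC_{i_k}$ and $\Delta(I)=\Delta_{i_1}*\cdots*\Delta_{i_k}$. As in \cite{Ki2}, $I$ is redundancy free if its entries are distinct.
\end{defn}

\noindent
Thus $\BC(I)$ is the pushforward of $\one$ from the Bott--Samelson variety of $I$. The following relations are classical for constructible sheaves (see \cite{Ro}). We check them in order to keep track of the Thom twists.

\begin{claim}\label{relations}
The objects $\Delta_i$ satisfy the braid relations up to equivalence. With $\sigma_i$ acting on $BT$ by the transposition, we also have
\[ \tw A*\Delta_i\simeq\Delta_i*\tw{\sigma_iA},\qquad \BC_i*\Delta_i\simeq\BC_i*\tw{-\alpha_i}, \]
\[ \Delta_i*\nabla_i\simeq\tw{-\alpha_i}\simeq\nabla_i*\Delta_i . \]
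\end{claim}
\begin{proof}
For a reduced word $I$, the intermediate flags are determined by the outer two. So $\Delta(I)$ is the extension by zero of $\one$ from the corresponding Bruhat stratum, which gives the braid relations. On the stratum supporting $\Delta_i$, the graded lines of $F$ and $F'$ are isomorphic after transposing $i$ and $i+1$. This gives the first formula.

Convolving on the right with $\Delta_i$ means integrating, with compact supports, over the affine line of intermediate flags different from $F'$. This line is a torsor under $\alpha_i$, so the second formula is \eqref{affine}. For $\nabla_i*\Delta_i$, the integrand is constant over the locus $F=F'$. Off that locus it has the form $u_*\one$, with $u$ the complement of the section $F$. Now apply \eqref{affine} and \eqref{vanish}. The other order is symmetric.
\end{proof}

\begin{defn}(The sheaf of strict broken symmetries)\label{sB}

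\noindent
By claim \ref{relations}, the objects
\[ \sBC(\sigma_i)=\Delta_i[1]=\cofib(\BC_i\to\delta), \]
\[ \sBC(\sigma_i^{-1})=\nabla_i*\tw{\alpha_i}[-1]=\fib(\delta\to\BC_i*\tw{\alpha_i}) \]
are mutually inverse and satisfy the braid relations. Convolving along a word defines $\sBC(w)\in\cH_r$ for any braid $w$, and its equivalence class is independent of the word. A word also filters $\sBC(w)$ by its cube of resolutions.
\end{defn}

\section{The microlocal trace and the Markov properties}\label{Markov}

\noindent
Let $H$ be one of the groups $B$, $G$. A \emph{pointed $H$-scheme} is a smooth separated $H$-scheme $X$ with a fixed $\Z$-point $e$. Maps are equivariant and preserve $e$. We need the following motivic form of microlocalization \cite{KS}, which is proved in Appendix \ref{App1}.

\begin{claim}\label{micro}
There are exact functors $\mu:\SH([X/H])\to\SH([T_e^\vee X/H])$ with the following properties.
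\begin{enumerate}[(a)]
\item If $X$ is a point, $\mu$ is the identity. In general $\mu$ commutes with restriction of the group and with pushforward along $[X/B]\to[X/G]$, and $\mu(S^\xi\otimes\cF)\simeq S^{\xi_e}\otimes\mu\cF$.
\item If $f$ is a closed immersion, then $\mu f_*\simeq(df^\vee)^*\mu$.
\item If $f$ is smooth, then $\mu f^*\simeq S^{-\ker df}\otimes(df^\vee)_*\mu$.
\item Let $q:X\to X_0$ be smooth of relative dimension one, with a section whose open complement is $u$. Write $T_eX=T_eX_0\oplus\cL$, where $\cL=\ker dq$. Let $\pi:T_e^\vee X\to T_e^\vee X_0$ be the projection, and let $j$ be the inclusion of the locus where the coordinate in $\cL^\vee$ is nonzero. Then
\[ \mu(q^*\cF\otimes u_!\one)[1]\simeq j_*j^*\pi^*\mu\cF, \]
\[ S^{\cL}\otimes\mu(q^*\cF\otimes u_*\one)[-1]\simeq j_!j^*\pi^*\mu\cF . \]
\item For $E\in\SH(\Z)$ there is a natural map $c_E:\mu(\cF)\otimes E\to\mu(\cF\otimes E)$, compatible with the equivalences in (a)--(c). The same construction defines $\mu$ on modules over any commutative ring in $\SH(\Z)$.
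\end{enumerate}
\end{claim}

\begin{defn}(The varieties $Y_r$)\label{Y}

\noindent
Let $W=\Z^N$. A pair $z\in\End(V)$, $v\in\Hom(W,V)$ is cyclic if the induced map $W[z]\to V$ is onto. Let
\[ Y_r=\{(z,v)\ \text{cyclic},\ z\in\fn\}/B,\qquad \kappa:Y_r\to[\fn/B]. \]
The map $\kappa$ is smooth, as cyclicity is an open condition. Taking preimages of the flag identifies $Y_r$ with the scheme of chains of submodules
\[ M_0\subset M_1\subset\cdots\subset M_r=W[z], \]
in which each $\cL_j=M_j/M_{j-1}$ is a line bundle killed by $z$.
\end{defn}

\noindent
Forgetting $M_0$ gives a map $b:Y_r\to Y_{r-1}$. It is the bundle of line quotients of the rank $N$ bundle $\cN=M_1/zM_1$. Filtering $M_r/zM_1$ by $M_1$, and then instead by $zM_r$, shows that $[\cN]=N$ in $K_0$. For $r\geq2$, multiplication by $z$ embeds $\cL_2$ as a subbundle of $\cN$. The matrix entry $z_{12}:\cL_2\to\cL_1$ is the composite $\cL_2\subset\cN\to\cL_1$. Two consequences will be used:
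\begin{itemize}
\item The locus $z_{12}=0$ is a $\Pp^{N-2}$-bundle over $Y_{r-1}$.
\item The locus $z_{12}\neq0$ is the space of retractions $\cN\to\cL_2$. It is a torsor over $Y_{r-1}$ under $\Hom(\cN/\cL_2,\cL_2)$, which has class $N[\cL_2]-1$.
\end{itemize}
We write $\theta_j=N[\cL_j]-1$.

\begin{defn}(The microlocal trace)\label{trace}

\noindent
Regard $\cF\in\cH_r$ as a $B$-equivariant sheaf on $G/B$, pointed by the standard flag. The trace form identifies $(\fg/\fb)^\vee$ with $\fn$. Define
\[ \tau(\cF)=\Gamma(Y_r,\kappa^*\mu\cF)\in\SH(\Z). \]
Since $Y_r$ is proper, $c_E$ induces a map $c_E:\tau(\cF)\otimes E\to\tau(\cF\otimes E)$.
\end{defn}

\begin{claim}\label{M1}(The first Markov property)

\noindent
For all $\cF,\cG\in\cH_r$ we have $\tau(\tw{-\fb}*\cF*\cG)\simeq\tau(\tw{-\fb}*\cG*\cF)$. If $\cG$ is $\tw A$ or $\sBC(w)$, then $\tau(\cF*\cG)\simeq\tau(\cG*\cF)$. These equivalences are compatible with the maps $c_E$.
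\end{claim}
\begin{proof}
Let $G$ and $B$ act on $G$ by conjugation, with base point $1$. Consider Lusztig's functor $\ch=\pi_*a^*$ for the maps
\[ B\backslash G/B\xleftarrow{\ a\ }[G/_{\rm ad}B]\xrightarrow{\ \pi\ }[G/_{\rm ad}G],\qquad a(g,F)=(F,gF). \]
By base change, $\ch(\cF*\cG)$ is the pushforward of $\cF(F,F')\otimes\cG(F',gF)$ from the stack of triples $(g,F,F')$. The automorphism $(g,F,F')\mapsto(g,F',gF)$ identifies it with $\ch(\cG*\cF)$.

The map $a$ comes from the smooth map $G\to G/B$, whose differential has kernel $\fb$. By claim \ref{micro}(a),(c), the sheaf $\mu\ch(\cF)$ is the pushforward of $S^{-\fb}\otimes\mu\cF$ along the proper map $[\fn/B]\to[\fg/G]$. Let $Q$ be the quotient by $G$ of the space of all cyclic pairs, with $z\in\fg$ arbitrary. Then $Y_r=Q\times_{[\fg/G]}[\fn/B]$, so proper base change gives
\[ \tau(\tw{-\fb}*\cF)\simeq\Gamma(Q,\mu\ch(\cF)|_Q). \]
This proves the first statement. Compatibility with $c_E$ follows from claim \ref{micro}(e), since apart from $\mu$ we have only used pullbacks, proper pushforwards and tensor products.

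The class $\sigma_i[\fb]$ is obtained from $[\fb]$ by replacing $\alpha_i$ with its dual. So $S^{\sigma_i\fb}\simeq S^\fb$, and $\tw\fb$ commutes with $\Delta_i$ by claim \ref{relations}. It also commutes with $\tw A$. The second statement follows by applying the first to $\tw\fb*\cF$ and $\cG$.
\end{proof}

\noindent
Let $\iota:\cH_r\to\cH_{r+1}$ add a new first strand. That is, $\iota$ pulls back along $V\mapsto V/F_1$ to the closed substack $F_1=F_1'$, and then extends by zero. It is monoidal by base change, and it raises the indices of $\sigma_i$ and $\cL_j$ by one.

\begin{claim}\label{M2}(The second Markov property)

\noindent
For all $\cF\in\cH_r$,
\[ \tau(\iota\cF*\sBC(\sigma_1))\simeq\tau(\cF),\qquad \tau(\iota\cF*\sBC(\sigma_1^{-1}))\simeq\tau(\tw{-\theta_1}*\cF). \]
\end{claim}
\begin{proof}
In the flag variety of $\GL_{r+1}$, with standard flag $F$, consider the smooth closed subschemes
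\[ X_0=\{F':F_1'=F_1\}\;\subset\;X=\{F':F_1\subset F_2'\}. \]
Replacing $F_1'$ by $F_1$ defines a $\Pp^1$-bundle $q:X\to X_0$, of which $X_0$ is a section. Let $u$ be its complement. The only intermediate flag that contributes to $\iota\cF*\Delta_1$ or $\iota\cF*\nabla_1$ at $F'$ is $q(F')$. So these sheaves are $q^*\cF\otimes u_!\one$ and $q^*\cF\otimes u_*\one$, supported on $X$.

Here $\ker dq=\alpha_1^\vee$. The restriction of a covector $z$ to $T_eX_0$ is the endomorphism induced by $z$ on $V/F_1$, and its restriction to $\ker dq$ is $z_{12}$. Apply claim \ref{micro}(a),(b),(d), and then pull back along the smooth map $\kappa$. With $j$ the inclusion of $\{z_{12}\neq0\}$ in $Y_{r+1}$, we obtain
\[ \kappa^*\mu(\iota\cF*\sBC(\sigma_1))\simeq j_*j^*b^*\kappa^*\mu\cF, \]
\[ \kappa^*\mu(\iota\cF*\sBC(\sigma_1^{-1}))\simeq j_!j^*b^*\kappa^*\mu\cF . \]
The map $b$ is proper. The map $bj$ is a torsor under a bundle of class $\theta_1$, in the indexing of $Y_r$. Now push forward along $b$ and use \eqref{affine}.
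\end{proof}

\noindent
To prove finiteness, we reduce to redundancy free sequences by an induction of the kind used in \cite{Ra}.

\begin{claim}\label{reduce}
Suppose that $I$ is not redundancy free. By cyclic rotations, and by interchanging adjacent entries that differ by more than one, it can be made to contain $(i,i)$ or $(i,i-1,i)$ as a consecutive subsequence.
\end{claim}
\begin{proof}
Call a cyclic interval between two successive occurrences of a repeated entry $i$ an $i$-gap if it does not contain $i+1$. The largest repeated entry $i$ has a gap, because $i+1$ occurs at most once. Now take the least $i$ that has a gap. This gap contains $i-1$ at most once, since otherwise it would contain an $(i-1)$-gap. All its other entries commute with $i$, so we may move its two ends inward.
\end{proof}

\noindent
Replacing $(i,i)$ by $(i)$, or $(i,i-1,i)$ by one of $(i-1,i,i-1)$, $(i)$, $(i-1)$, lowers the sum of the entries. We will induct on this sum three times.

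\begin{claim}\label{free}
Let $I$ be redundancy free of length $k$, and let $Y_I\subset Y_r$ be the locus where $z_{i,i+1}=0$ for all $i\in I$. Then
\[ \tau(\tw\xi*\BC(I))\simeq\Gamma(Y_I,S^{\xi-\sum_{i\in I}\alpha_i}). \]
This spectrum is built from $N^{r-k}(N-1)^k$ spheres of the form $\one(n)[2n]$, and $c_E$ is an equivalence on $\tw\xi*\BC(I)$.
\end{claim}
\begin{proof}
The Bott--Samelson variety of $I$ embeds in $G/B$, since the last flag determines the others. Its tangent space at $e$ is $\bigoplus_{i\in I}\alpha_i^\vee$. Apply claim \ref{micro}(b) to this embedding and \ref{micro}(c) to the map to a point. This gives the formula, and \ref{micro}(e) gives the statement about $c_E$.

The scheme $Y_I$ is a tower of $k$ bundles with fiber $\Pp^{N-2}$ and $r-k$ bundles with fiber $\Pp^{N-1}$. Vector bundles on $\A^n_\Z$ are trivial, so $Y_I$ is paved by the stated number of affine spaces. As $Y_I$ is proper, we may compute with compact supports, and each affine space contributes one sphere.
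\end{proof}

\noindent
Let $\cH^f_r$ be the stable subcategory generated by the objects $\tw\xi*\Delta(I)$. By claim \ref{relations} it is closed under convolution. By \eqref{skein} it contains every $\BC(I)$ and every $\sBC(w)$.

\begin{claim}\label{finite}
For $\cF\in\cH^f_r$, the spectrum $\tau(\cF)$ is finite cellular, and $c_E$ is an equivalence for every $E$.
\end{claim}
\begin{proof}
The objects with these two properties form a stable subcategory. We show that it contains $\tw\xi*\Delta(I)$ for all $\xi$, by induction on the sum of the entries of $I$. By claims \ref{relations} and \ref{M1}, this assertion is unaffected by the moves of claim \ref{reduce}.

If $I$ is redundancy free, then $\Delta(I)$ is built from the $\BC(J)$ with $J\subseteq I$, and claim \ref{free} applies. If $I$ contains $(i,i-1,i)$, use the braid relation. If $I$ contains $(i,i)$, use the cofiber sequence
\[ \Delta_i*\Delta_i\to\BC_i*\tw{-\alpha_i}\to\Delta_i \]
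given by \eqref{skein} and claim \ref{relations}. It builds $\Delta_i*\Delta_i$ from twists of $\Delta_i$ and $\delta$, and the twists can be moved to the left.
\end{proof}

\begin{defn}(The spectrum of a link)\label{spectrum}

\noindent
Let $L$ be the closure of a braid $w$. For a component $K$ of $L$, let $r_K$ be its number of strands and $w_K$ the signed number of its self-crossings. The strands of $K$ are permuted cyclically, so $n_K=(r_K-w_K-1)/2$ is an integer. Choose a strand $j_K$ of each component, and define
\[ \X_N(L)=\tau\Big(\Big\langle\sum_Kn_K\theta_{j_K}\Big\rangle*\sBC(w)\Big)^\vee . \]
The dual exists and is finite cellular by claim \ref{finite}.
\end{defn}

\begin{thm}\label{invariance}
Up to equivalence, $\X_N(L)$ depends only on the oriented link $L$. The same holds if each component $K$ carries in addition an object $A_K\in\SH(B\Gm)$, finitely built from Thom spheres, which is pulled back along $\cL_{j_K}$ and tensored into the twist.
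\end{thm}
\begin{proof}
The object $\sBC(w)$ and the integers $n_K$ depend only on the braid. A twist on one strand can be moved through $\sBC(w)$ by claim \ref{relations}, and returned to the front by claim \ref{M1}. This moves it to the next strand of the same component. So the choice of the $j_K$ is immaterial. The same two claims give invariance under conjugation.

By Markov's theorem, it remains to compare $w$ with $\iota(w)\sigma_1^{\pm1}$. Choose the $j_K$ among the old strands, and let $K$ be the component that acquires the new strand. Positive stabilization does not change $n_K$. Negative stabilization raises $n_K$ by one, and this cancels the twist $\tw{-\theta_1}$ in claim \ref{M2}.
\end{proof}

\section{Soergel bimodules and $sl(N)$-link homology}\label{Soergel}

\noindent
Let $R=\Z[x_1,\ldots,x_r]$ with $|x_j|=2$, and let $\mathsf B_I=R\otimes_{R^{\sigma_{i_1}}}\cdots\otimes_{R^{\sigma_{i_k}}}R$. Let $\cD_r$ be the diagrammatic Soergel category over $\Z$, whose objects are the positive sequences $I$. We use the following facts from \cite{EK,EW}. The descriptions of morphism spaces are cases of the double leaves basis.
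\begin{enumerate}[(D1)]
\item There is a graded monoidal functor $I\mapsto\mathsf B_I$. Each $(i)$ is biadjoint to itself.
\item Up to grading shifts, in the additive closure we have $(i,i)\cong(i)\oplus(i)$, $(i,j)\cong(j,i)$ for $|i-j|>1$, and $(i,j,i)\oplus(j)\cong(j,i,j)\oplus(i)$ for $|i-j|=1$.
\item $\End(\emptyset)=R$. The group $\End((i))$ is spanned by the maps $f\otimes g$ given by placing polynomials on the two sides of the strand. The two closures of $f\otimes g$ are $f(g-\sigma_ig)$ and $g(f-\sigma_if)$.
\item If $I$ is redundancy free, then $\Hom(\emptyset,I)$ and $\Hom(I,\emptyset)$ are free of rank one over $R$. Their generators compose to $\pm\prod_{i\in I}(x_i-x_{i+1})$.
\end{enumerate}

\begin{defn}(State functors)\label{state}

\noindent
By claim \ref{reduce} and induction, there is at most one function $d(I)$ that is additive on the additive closure of $\cD_r$ (ignoring grading shifts), is invariant under rotation, and equals $N^{r-k}(N-1)^k$ on redundancy free sequences of length $k$. By the MOY relations, the value at $q=1$ of the $sl(N)$ polynomial of the closed web of $I$ is such a function.

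\smallskip\noindent
A state functor is a graded additive functor $\Phi$ from $\cD_r$ to graded abelian groups, such that $\Phi(I)$ is free of rank $d(I)$ and $\Phi(\emptyset)\cong R/(x_1^N,\ldots,x_r^N)$ as graded $R$-modules.
\end{defn}

\noindent
The Robert--Wagner state spaces of closed webs, with the equivariant parameters set to zero, are free of rank $d(I)$ \cite{RW}. The category $\cD_r$ acts on them by foams \cite{MV,KRW}. These references work over $\Q$. However, the generators of $\cD_r$ act by integral foams and the state spaces are torsion free, so the relations hold over $\Z$. Thus foams give a state functor.

\medskip\noindent
The Rouquier complex of a braid word is the product of the complexes $(i)\to\emptyset$ for $\sigma_i$ and $\emptyset\to(i)$ for $\sigma_i^{-1}$. In both, $\emptyset$ is unshifted in homological degree zero and the map is homogeneous of degree zero. Let $C_N(w)$ be the result of applying the foam functor to it and lowering the quantum degree by $2(N-1)\sum_Kn_K$. Its cohomology is what we call $\KR_N(L)$. Up to the usual choice of mirror image, this differs from the standard normalization by a quantum shift that depends only on the number of components and the total linking number.

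\medskip\noindent
The next claim lets us recognize this complex from ranks alone. Its proof is a version of the universal construction used in \cite{RW}.

\begin{claim}\label{unique}
Any two state functors are isomorphic.
\end{claim}
\begin{proof}
Let $\varepsilon:R\to\Z$ take the coefficient of $(x_1\cdots x_r)^{N-1}$. Consider the pairing
\[ \Hom(\emptyset,I)\times\Hom(I,\emptyset)\to\Z,\qquad(\phi,\psi)\mapsto\varepsilon(\psi\circ\phi). \]
Let $\rho_p(I)$ be its rank modulo a prime $p$. We first show that $\rho_p=d$. Clearly $\rho_p$ is additive on direct sums.

By adjunction, both pairs $(\phi,\psi)$ for the sequence $(i,I)$ and pairs for the sequence $(I,i)$ correspond bijectively to pairs of maps $(i)\to I\to(i)$. The two pairings are $\varepsilon$ of the two closures of the composite. These agree by (D3), since $\varepsilon$ is invariant under $\sigma_i$. So $\rho_p$ is invariant under rotation.

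Let $I$ be redundancy free. The form $\varepsilon$ is nondegenerate on $\F_p[x_1,\ldots,x_r]/(x_j^N)$. So by (D4), $\rho_p(I)$ is the dimension of the ideal generated there by $\prod_{i\in I}(x_i-x_{i+1})$. If $P$ is a finite-dimensional $\F_p[y]/(y^N)$-module, then $y-x$ has cokernel $P$ on $P\otimes\F_p[x]/(x^N)$. Its image therefore has dimension $(N-1)\dim P$. Adjoining one variable at a time gives $\rho_p(I)=N^{r-k}(N-1)^k$. Hence $\rho_p=d$.

Now let $\Phi$ be a state functor. The pairing factors as
\[ \Hom(\emptyset,I)\longrightarrow\Phi(I)\longrightarrow\Hom_\Z(\Hom(I,\emptyset),\Z), \]
by the maps $\phi\mapsto\Phi(\phi)(1)$ and $y\mapsto(\psi\mapsto\varepsilon(\Phi(\psi)y))$. Modulo any prime, the composite has rank equal to the rank of $\Phi(I)$. So the first map is onto and the second is injective, modulo every prime and hence over $\Z$. Therefore $\Phi(I)$ is the quotient of $\Hom(\emptyset,I)$ by the radical of the pairing. This identification is graded and natural in $I$.
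\end{proof}

\noindent
Let $\MZ$ be Spitzweck's motivic cohomology spectrum \cite{Sp}. It is an oriented commutative ring, compatible with base change. So Thom spheres become Tate twists after tensoring with $\MZ$. The groups $\Ho^{a,b}(\Spec\Z)$ vanish if $b<0$, if $a>2b$, or if $a=2b\neq0$, and $\Ho^{0,0}=\Z$.

\medskip\noindent
Call a finite sum of modules $\MZ(n)[2n]$ a \emph{pure Tate motive}. For $\MZ$-modules, put $\Hom^\bullet(M,M')=\bigoplus_n[M,M'(n)[2n]]$, with the $n$th summand in degree $2n$. By the vanishing just recalled, $\Hom^\bullet(\MZ,-)$ identifies the homotopy category of pure Tate motives with that of evenly graded, finitely generated free abelian groups. In particular, a summand of a pure Tate motive is pure Tate. The following is proved in Appendix \ref{App2}.

\begin{claim}\label{Erw}
Equivariant cohomology is a monoidal equivalence from the category of the objects $\BC(I)\otimes\MZ$, with morphisms $\Hom^\bullet$, to the category of the bimodules $\mathsf B_I$. It carries the two maps in definition \ref{sB} to the two Rouquier differentials, up to sign.
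\end{claim}

\begin{thm}\label{webs}
The motive $M(I)=\tau(\BC(I))\otimes\MZ$ is pure Tate, and $I\mapsto\Hom^\bullet(\MZ,M(I))$ is a state functor.
\end{thm}
\begin{proof}
By claim \ref{finite}, $M(I)\simeq\tau(\BC(I)\otimes\MZ)$. So by (D1) and claim \ref{Erw}, $M$ is a graded additive functor on $\cD_r$. The twist $\tw{-\fb}$ becomes a Tate twist, so claim \ref{M1} shows that $M(I)$ is invariant under rotation of $I$.

If $I$ is redundancy free, then $M(I)$ is pure Tate of rank $N^{r-k}(N-1)^k$. This follows from claim \ref{free}, since extensions of pure Tate motives split. For general $I$, claim \ref{reduce} and (D2) express $M(I)$ as a summand of a sum of Tate twists of motives $M(J)$, where $J$ has smaller sum. By induction $M(I)$ is pure Tate, and its rank is $d(I)$ by definition \ref{state}.

Finally, claim \ref{micro}(a),(b) gives $\Hom^\bullet(\MZ,M(\emptyset))=\Ho^{2*,*}(Y_r)$, with $x_j$ acting by $c_1(\cL_j)$. In the tower defining $Y_r$ each bundle $\cN$ has trivial Chern classes. The projective bundle formula therefore gives $R/(x_1^N,\ldots,x_r^N)$.
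\end{proof}

\section{Spectral sequences and realizations}\label{SS}

\noindent
Let $\mathcal T$ be the stable category of $\MZ$-modules generated by the pure Tate motives. We have $[M,M'[n]]=0$ for pure $M,M'$ and $n>0$. So Bondarko's theory \cite[Sections 2.4, 3.2, 4.3]{Bo} applies, and gives the following. Suppose that an object of $\mathcal T$ has a finite filtration with layers $M^t[-t]$, where the $M^t$ are pure. Then the complex $(M^t,d_1)$, called the \emph{weight complex}, is an invariant of the object up to homotopy equivalence. For any cohomological functor, the spectral sequence of the filtration is an invariant of the object from $E_2$ on.

\begin{proof}[Proof of Theorem A]
Finiteness and invariance are claim \ref{finite} and theorem \ref{invariance}. For the unknot, take $r=1$, so that $Y_1=\Pp^{N-1}$.

The cube of a braid word filters $\X_N(L)^\vee\otimes\MZ$ with layers $M^t[-t]$. Each $M^t$ is a sum of Tate twists of the motives $M(J)$ at the vertices of homological degree $t$. It is pure by theorem \ref{webs}. By claim \ref{Erw}, the complex $(M^t,d_1)$ is obtained by applying $M$ to the Rouquier complex and twisting by the rank $(N-1)\sum_K n_K$ of the framing correction. Theorem \ref{webs} and claim \ref{unique} identify it with $C_N(w)$:
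\begin{equation}\label{layers}
M^t=\bigoplus_nC_N^{t,2n}(w)\otimes\MZ(-n)[-2n].
\end{equation}
This is the assertion about the weight complex.

By Geisser--Levine \cite{GL}, $\Ho^{a,b}(\F_p;\Z/p^m)$ vanishes for $a\neq b$, and equals $K^M_b(\F_p)/p^m$ for $a=b$. So it is $\Z/p^m$ in bidegree $(0,0)$, and zero otherwise. Consider the spectral sequence of the filtration that computes $\Ho^{*,b}(\X_N(L)_{\F_p};\Z/p^m)$. By \eqref{layers}, its $E_1$-term is the single row $C_N^{t,2b}(w)\otimes\Z/p^m$, in total degree $t+2b$. The stated isomorphism follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
Complex realization is exact and symmetric monoidal. It takes motivic spheres to spheres and $\MZ$ to the Eilenberg--MacLane spectrum. So $X_N(L)$ is a finite spectrum. By \eqref{layers}, the spectral sequence of the filtration has $E_1^{t,s}=C_N^{t,s}(w)$ and converges to $\Ho^*(X_N(L);\Z)$. Its pages from $E_2$ on are invariants of the motive, hence of $L$. Since $s$ is even, $d_q=0$ for even $q$.

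After tensoring with $\Z_p$, Artin's comparison theorem identifies the spectral sequence with that of the $p$-adic \'etale realization over $\overline\Q$ (see \cite{CD2} for this realization). The filtration is defined over $\Q$, so $\mathrm{Gal}(\overline\Q/\Q)$ acts on the spectral sequence and on its abutment. Choose an element $\gamma$ whose cyclotomic character $\chi\in\Z_p^\times$ is a primitive root modulo $p$. By \eqref{layers}, $\gamma$ acts on $E_q^{t,s}\otimes\Z_p$ by $\chi^{-s/2}$. The differential $d_{2n+1}$ lowers $s$ by $2n$, so it is killed by $\chi^n-1$. This is a unit unless $p-1$ divides $n$, which proves the vanishing statement.

Suppose that $2(p-1)>h$. The first possible differential, $d_{2p-1}$, raises $t$ by more than $h$. So the spectral sequence collapses at $p$. In a fixed total degree, the nonzero layers have values of $s/2$ that differ by at most $h/2<p-1$. The eigenvalues of $\gamma$ on them are therefore distinct modulo $p$, and its eigenspaces split the filtration. Finally, finitely generated $\Z_{(p)}$-modules that become isomorphic over $\Z_p$ are isomorphic.
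\end{proof}

\begin{corr}\label{HHH}
For a knot $K$ there is a finite spectrum $X'_N(K)$, which is a knot invariant, such that for all sufficiently large $N$
\[ \Ho^*(X_N'(K);\Q)\cong\overline{\mathrm{HHH}}(K)\otimes\Ho^*(S^{2N-1};\Q). \]
Here $\overline{\mathrm{HHH}}(K)$ is reduced triply graded homology. It is regraded as in \cite[Theorem 1]{Ra}, and then taken with its total degree, up to an overall shift.
\end{corr}
\begin{proof}
In theorem \ref{invariance}, let $A_K$ be the cofiber of the Euler class $S^{-\cL}\to\one$ on $B\Gm$, and take the complex realization. The weight complex is now the cone of $x=x_{j_K}$ on $C_N(w)$. The collapse argument for Theorem B applies unchanged.

Work over $\Q$, and let $\tilde C$ be the equivariant foam complex in which dots satisfy $x^N=a$. Its terms are free of finite rank over $\Q[a]$, and hence over $\Q[x]$. Moreover $C_N(w)=\tilde C/x^N$. So the cone is quasi-isomorphic to the Koszul complex of $\tilde C$ on the pair $(x,x^N)$. As $x$ divides $x^N$, this is the tensor product of the reduced complex $C_N(w)/x$ with an exterior algebra on a class of bidegree $(-1,2N)$. For large $N$, the reduced homology is a regrading of $\overline{\mathrm{HHH}}(K)$ by \cite[Theorem 1]{Ra}.
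\end{proof}

\begin{example}(The Hopf link)

\noindent
Let $L$ be the closure of $\sigma_1^2$, so that both integers $n_K$ vanish. Claim \ref{relations} gives a cofiber sequence
\[ \BC_1*\tw{-\alpha_1}[1]\to\sBC(\sigma_1)\to\sBC(\sigma_1^2). \]
Applying claims \ref{free} and \ref{M2} and dualizing, we obtain a cofiber sequence
\[ \Sigma^{-2}\,Y_{(1)}^{\alpha_1\oplus\alpha_1}\longrightarrow X_N(L)\longrightarrow\Sigma^\infty\mathbb{CP}^{N-1}_+ . \]
The first term is a Thom spectrum over the manifold $Y_{(1)}$ of pairs of orthogonal lines in $\mathbb C^N$. All cells are even, so the cohomology is free of rank $N(N-1)+N=N^2$.
\end{example}

\section{Appendix: Specialization and the Fourier transform}\label{App1}

\noindent
Here we prove claim \ref{micro}. As in \cite{KS}, $\mu$ is a specialization followed by a Fourier transform. For the first we use Ayoub's unipotent nearby cycles \cite{Ay}. For the second we use the kernel of Laumon's homogeneous Fourier transform \cite{La}; see \cite{Kh} for that transform on motivic sheaves. We verify directly the few properties that we need.

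\begin{defn}(Nearby cycles)

\noindent
Let $p:\Gm\to\Spec\Z$, and let $\Lambda$ be the commutative algebra $p_*\one$. Put $\mathcal U=\one\otimes_{p^*\Lambda}\one\in\SH(\Gm)$. Here $p^*\Lambda$ acts on the first factor by the counit, and on the second by evaluation at $1\in\Gm$. For a stack $D$ over $\A^1$, let $i_0:D_0\to D$ and $j_\eta:D_\eta\to D$ be the parts over $0$ and $\Gm$. Define
\[ \Upsilon(\cF)=i_0^*j_{\eta*}(\cF\otimes\mathcal U). \]
\end{defn}

\noindent
For a map $f$ over $\A^1$ there is an exchange map $f^*\Upsilon\to\Upsilon f^*$, compatible with composition. It is an equivalence if $f$ is smooth, by smooth base change. By proper base change and the projection formula, $\Upsilon$ commutes with proper pushforward. For $\cG\in\SH(D)$ there is also a natural projection map
\begin{equation}\label{proj}
\Upsilon(\cF)\otimes\cG|_{D_0}\longrightarrow\Upsilon(\cF\otimes\cG|_{D_\eta}),
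\end{equation}
which is an equivalence if $\cG$ is invertible.

\medskip\noindent
Let $D=\A^1$ and $E\in\SH(\Z)$. We show that $\Upsilon(p^*E)\simeq E$, naturally in $E$ and compatibly with \eqref{proj}. The sheaf $j_{\eta*}p^*E$ is the cofiber of a map from a sheaf supported at $0$ to a constant sheaf. For each of these, global sections agree with the stalk at $0$. So the restriction map $p_*\to i_0^*j_{\eta*}$ is an equivalence on all objects pulled back from $\SH(\Z)$. Both functors preserve colimits, and the bar construction for $\mathcal U\otimes p^*E$ consists of such objects. Also $p_*p^*\simeq\Lambda\otimes(-)$, since $\Sigma^\infty\mathbb G_{m+}$ is a sum of two spheres. Hence
\[ \Upsilon(p^*E)\simeq p_*(\mathcal U\otimes p^*E)\simeq(\Lambda\otimes_\Lambda\one)\otimes E\simeq E . \]

\begin{defn}(Microlocalization)

\noindent
For a pointed $H$-scheme $X$, let $D_X\to\A^1$ be the deformation to the normal cone of $e$. Its part over $\Gm$ is $X\times\Gm$, and its special fiber is $T_eX$. Put $\nu\cF=\Upsilon(\cF|_{X\times\Gm})$, computed on $[D_X/H]$.

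\smallskip\noindent
Let $\Psi\in\SH(\A^1)$ be the $*$-pushforward of $\one$ from $\A^1\setminus\{1\}$. Its stalk at $0$ is $\one$, and its compactly supported cohomology vanishes by \eqref{vanish}. For a representation $U$ of $H$, define
\[ \Four(\cG)=\mathrm{pr}_{2!}(\mathrm{pr}_1^*\cG\otimes\mathrm{ev}^*\Psi), \]
using the projections from $U\times U^\vee$ and the evaluation map to $\A^1$. Finally, put $\mu=\Four\circ\,\nu$.
\end{defn}

\begin{proof}[Proof of claim \ref{micro}]
A smooth map or closed immersion $f$ of pointed schemes induces a map of the same kind on the spaces $D_X$. So $\nu f^*\simeq df^*\nu$ in the first case, and $\nu f_*\simeq df_*\nu$ in the second. The properties of $\Upsilon$ above also give the analog of (a) for $\nu$.

The functor $\Four$ commutes with the operations in (a) by base change and the projection formula. For the same reason, any linear map $g$ satisfies
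\begin{equation}\label{four}
\Four\circ\, g_!\simeq(g^\vee)^*\circ\Four .
\end{equation}
Applying this to $g$ and to $g^\vee$ is consistent with the symmetric form of the kernel: restricting $\Four(\cG)$ along $g^\vee$ is the same as first integrating $\cG$ along $g$. This proves (a) and (b).

For (c), let $g:U\to U'$ be onto. By \eqref{four} and \eqref{affine}, the restriction of $\Four(g^*\cG)$ to $U'^\vee$ is $S^{-\ker g}\otimes\Four(\cG)$. Off $U'^\vee$, we may locally choose a vector in $\ker g$ on which the covector takes the value $1$. Integrating first along the line that it spans gives the compactly supported cohomology of $\Psi$, which is zero. This proves (c).

The map $c_E$ is induced by \eqref{proj}, since $\Four$ commutes with tensoring by $E$. The equivalences above are composites of exchange maps, and these commute with the projection maps. All the operations used also act on modules. This proves (e).

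It remains to prove (d). The map $\tilde q:D_X\to D_{X_0}$ is smooth. It has a section $\tilde o$, with open complement $\tilde u$. Consider \eqref{proj} for the sheaf $\tilde q^*\cF$ and $\cG=\tilde o_*\one$. It is the pushforward of the exchange map for $\tilde o$, evaluated on $\tilde q^*\cF$. This is an equivalence, because $\tilde q\tilde o=\mathrm{id}$ and the exchange map for $\tilde q$ is an equivalence.

The sheaves $\tilde u_!\one$ and $\tilde u_*\one$ are built from $\one$ and invertible twists of $\tilde o_*\one$. So \eqref{proj} is an equivalence for them too. By purity they commute with restriction to the special fiber. Writing $u_0$ for the inclusion $\cL\setminus0\to\cL$, we conclude that
\[ \nu(q^*\cF\otimes u_!\one)\simeq\nu\cF\boxtimes u_{0!}\one,\qquad\nu(q^*\cF\otimes u_*\one)\simeq\nu\cF\boxtimes u_{0*}\one . \]

Let $\mathcal M^+$ and $\mathcal M^-$ be the left hand sides of the two formulas in (d). Let $o$ be the zero section of $\pi$, which is the closed complement of $j$. By (b), (c) and localization, there are cofiber sequences
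\[ o_*(S^{-\cL}\otimes\mu\cF)\to\pi^*\mu\cF\to\mathcal M^+,\qquad\mathcal M^-\to\pi^*\mu\cF\to o_*\mu\cF . \]
Thus $j^*\mathcal M^\pm\simeq j^*\pi^*\mu\cF$. It suffices to show that $o^*\mathcal M^-=0$ and $o^!\mathcal M^+=0$.

By \eqref{four}, $o^*\mathcal M^-$ is computed by first integrating $u_{0*}\one$ over $\cL$. This gives zero by \eqref{vanish}.

The counit $o^!\to\pi_!$ is an equivalence on objects of the form $o_*(-)$, and by homotopy invariance on objects of the form $\pi^*(-)$. So $o^!\mathcal M^+\simeq\pi_!\mathcal M^+$. The latter is an integral with compact supports over the $(y_0,y,\zeta)\in T_eX_0\times(\cL\setminus0)\times\cL^\vee$. Its integrand at the covector $\zeta_0$ is $\nu\cF(y_0)\otimes\Psi(\zeta_0(y_0)+\zeta(y))$. Since $y\neq0$, the argument of $\Psi$ is a coordinate on the line of $\zeta$. Integrating over that line first gives zero.
\end{proof}

\section{Appendix: Motives of Bott--Samelson varieties}\label{App2}

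\noindent
Claim \ref{Erw} is an integral motivic form of Soergel's Erweiterungssatz. Versions with field coefficients appear in \cite{SVW,EKe}. We give the usual argument, which works over $\Z$. All objects in this section are tensored with $\MZ$.

\begin{proof}[Proof of claim \ref{Erw}]
We have $\Ho^{2*,*}(BB)=R$ and $\Ho^{2*+1,*}(BB)=0$. Let $\mathbb H(\cF)=\Hom^\bullet(\one,\cF)$, where $\one$ is the constant sheaf on $B\backslash G/B$. This is an $R$-bimodule. Cup product on the stack of three flags gives natural maps $\mathbb H(\cF)\otimes_R\mathbb H(\cG)\to\mathbb H(\cF*\cG)$.

Let $Z_I$ be the Bott--Samelson variety of chains $(F=F^0,F^1,\ldots,F^k)$ of type $I$. It is a tower of projectivized rank two bundles. The projective bundle formula gives $\mathbb H(\BC(I))=\Ho^{2*,*}([Z_I/B])=\mathsf B_I$, and shows that $\mathbb H$ is monoidal on these objects.

Convolution with $\BC_i$ is pushforward followed by pullback along a $\Pp^1$-bundle. Hence $\BC_i$ is dualizable, with dual $\BC_i(1)[2]$. Monoidal functors preserve duals. It is therefore enough to show that
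\[ \Hom^\bullet(\delta,\BC(I))\longrightarrow\Hom_{R\text{-}R}(R,\mathsf B_I)=\{m\in\mathsf B_I: xm=mx\text{ for all }x\in R\} \]
is bijective. The source is the equivariant cohomology of $Z_I$ with supports in the locus $F^k=F$, and the map forgets the supports.

Stratify $Z_I$ by the relative positions $g_j$ of the pairs $(F,F^j)$, which are permutations. We have $g_j\in\{g_{j-1},g_{j-1}\sigma_{i_j}\}$. Each of the $2^k$ strata is $B$-stable and is an iterated affine line bundle. By purity, it contributes one Tate twist of the unit to the pushforward to $BB$. The closure relations refine to the product of the Bruhat orders, so we can filter by closed unions of strata, beginning with those for which $g_k=1$. All extensions split, because $\Ho^{2*+1,*}(BB)=0$. So the source above maps isomorphically onto a direct summand of the free left $R$-module $\mathsf B_I$. The rank of this summand is the number of strata with $g_k=1$.

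Over the fraction field of $R$, the bimodule $\mathsf B_I$ is a sum of $2^k$ rank one bimodules, with right actions twisted by the permutations $g_k$. So the target has the same rank as the source. A direct summand of a free module equals any submodule of the same rank that contains it. This proves bijectivity.

The restriction $\BC_i\to\delta$ induces the multiplication $\mathsf B_{(i)}\to R$. The Gysin map $\delta\to\BC_i(1)[2]$ generates the free rank one module $\Hom^\bullet(\delta,\BC_i)$. It therefore induces the standard map $R\to\mathsf B_{(i)}$, up to sign.
\end{proof}

\end{document}
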